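\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Quasi-polynomial bounds for singular sets]{Quasi-polynomial bounds for singular sets\\ in optimal partitions and elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular set of the free interface in an optimal partition for the Dirichlet eigenvalues has $(n-2)$-dimensional Minkowski content at most $\exp(C\log^4D)$, where $D$ is the doubling index and $C$ does not depend on the number of cells.
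The proof uses only the two first variation formulas.
It gives the same bound for singular sets of solutions of elliptic equations with Lipschitz coefficients, and for critical sets when the coefficients are $C^{1,1}$. For these sets it improves the bound $\exp(CD^2)$ of Naber and Valtorta.
In particular, the singular set of a Laplace eigenfunction on a smooth closed manifold has $(n-2)$-dimensional measure at most $\exp(C\log^4\lambda)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Optimal partition problem}
Let $\Omega\subset\R^n$ be a bounded domain, and consider the problem
\begin{equation}\label{Partition}
\min\Big\{\sum_{k=1}^K\lambda_1(\Omega_k)\,:\,\Omega_1,\dots,\Omega_K\subset\Omega\text{ open and pairwise disjoint}\Big\}.
\end{equation}
Minimizers exist, and their normalized first eigenfunctions, extended by zero, form a locally Lipschitz map $u=(u_1,\dots,u_K)$; see \cite{CTV,CL}.
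The free interface $u^{-1}\{0\}$ is described by the Almgren frequency
\[
I(x,r)=\frac{r\int_{B_r(x)}|\nabla u|^2}{\int_{\partial B_r(x)}|u|^2}.
\]
It is a hypersurface near the points where $I(x,0^+)=1$. Its other points form the singular set, on which $I(x,0^+)\ge3/2$ by \cite{ST}.

Alper \cite{Alper} proved that the singular set is $(n-2)$-rectifiable and has locally finite Minkowski content. Dees \cite{Dees} obtained rectifiability for harmonic maps into buildings. The local structure near triple and tetrahedral junctions was later determined in \cite{OV,DSS}.
The size estimate of \cite{Alper} depends on a bound for the frequency through several compactness arguments, so it does not say how large the singular set can be. This is the question studied here.

\subsection{Singular sets and frequency}
The question is open already for a single equation $\dv(A\nabla v)=0$.
Lin \cite{Lin} conjectured that the singular set $\{v=|\nabla v|=0\}$ has $(n-2)$-dimensional measure at most $CD^2$, where $D$ is the frequency or, equivalently, the doubling index. See \cite{LM} for a discussion and for the version concerning critical sets.
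Finiteness of the measure for smooth coefficients is due to \cite{HHL,HHHN}.
After the work of Cheeger, Naber and Valtorta \cite{CNV}, Naber and Valtorta \cite{NV1} proved the bound $\exp(CD^2)$ for Lipschitz coefficients. This is the best bound we know of that holds in every dimension without analyticity.
For nodal sets, Logunov \cite{Logunov} replaced exponential bounds by polynomial ones. His argument is specific to codimension one.

\subsection{Main results}
We treat both problems within one class of maps. Throughout, $n\ge3$.

\begin{definition}
Let $A=(a^{ij})$ be a symmetric matrix field on $B_{10}$ with $\Lambda^{-1}\le A\le\Lambda$ and $|\nabla A|\le\Lambda$.
A nonzero map $u\in H^1(B_{10};\R^M)$ is \emph{$\Lambda$-stationary} if, for all compactly supported Lipschitz functions $\phi$ and vector fields $X$,
\begin{align}
\Big|\int a^{ij}\partial_iu\cdot(\phi\,\partial_ju+u\,\partial_j\phi)\Big|&\le\Lambda\int|\phi||u|(|u|+|\nabla u|),\label{Outer}\\
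\Big|\int a^{ij}\partial_iu\cdot(2\partial_ku\,\partial_jX^k-\partial_ju\,\dv X)\Big|&\le\Lambda\int|X|(|u|^2+|\nabla u|^2).\label{Inner}
\end{align}
It has \emph{doubling index at most $D$} if
\begin{equation}\label{Doubling}
\int_{B_{2r}(x)}|u|^2\le e^D\int_{B_r(x)}|u|^2\qquad\text{for }x\in B_2,\ r\le4.
\end{equation}
Its \emph{singular set} $\cS(u)$ consists of the points $y$ with $r^{-n}\int_{B_r(y)}|u|^2=O(r^{5/2})$ as $r\to0$.
\end{definition}

We write $B_r(E)$ for the $r$-neighborhood of a set $E$.

\begin{theorem}\label{Main}
Let $u$ be $\Lambda$-stationary with doubling index at most $D$, where $D\ge3$. Then there is $C=C(n,\Lambda)$ such that
\begin{equation}\label{MainEstimate}
\mathcal L^n\big(B_r(\cS(u)\cap B_1)\big)\le\exp(C\log^4D)\,r^2\qquad\text{for }0<r<1.
\end{equation}
In particular, $\mathcal H^{n-2}(\cS(u)\cap B_1)\le\exp(C\log^4D)$.
\end{theorem}

For optimal partitions we obtain the following form of the size estimate of \cite{Alper}.

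\begin{theorem}\label{MainPartition}
Let $u$ correspond to a minimizer of \eqref{Partition}, and let $\cS$ be the singular set of its free interface.
Suppose $B_{11R}(x_0)\subset\Omega$ and $100R^2\max_k\lambda_1(\Omega_k)\le1$, and set $\mathcal I=\sup_{x\in B_{2R}(x_0)}I(x,8R)$. Then
\[
\mathcal L^n\big(B_r(\cS\cap B_R(x_0))\big)\le\exp\big(C(n)\log^4(3+\mathcal I)\big)R^{n-2}r^2\qquad\text{for }0<r<R.
\]
The same holds, without the condition on the eigenvalues, for energy minimizing maps into a tree with one vertex.
\end{theorem}

The next theorem concerns linear equations.

\begin{theorem}\label{MainLinear}
Let $v\not\equiv0$ solve $\dv(A\nabla v)+b\cdot\nabla v+qv=0$ in $B_{10}$, with $A$ as above and $|b|,|q|\le\Lambda$.
\begin{enumerate}
\item[(A)] If $v$ has doubling index at most $D\ge 3$, then \eqref{MainEstimate} holds for the set $\{v=|\nabla v|=0\}$.
\item[(B)] If $q=0$, $|\nabla^2A|,|\nabla b|\le\Lambda$, and $\nabla v\not\equiv0$ has doubling index at most $D\ge3$, then \eqref{MainEstimate} holds for the critical set $\{\nabla v=0\}$.
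\item[(C)] If $\varphi\not\equiv 0$ solves $-\Delta_g\varphi=\lambda\varphi$, $\lambda\ge3$, on a smooth closed connected Riemannian $n$-manifold, then
$\mathcal H^{n-2}(\{\varphi=|\nabla\varphi|=0\})\le\exp(C(g)\log^4\lambda)$.
\end{enumerate}
\end{theorem}

In (A), $D$ is controlled linearly by the frequency of $v$ on one larger ball \cite{GL}.

\subsection{Strategy of the proof}
The covering arguments of \cite{NV1,NV2,DLMSV,Alper} lower the frequency by a small additive amount at each step and lose a factor each time, so they cannot give a subexponential bound.
As in \cite{Logunov}, we lower the frequency by a \emph{factor}, here $1-c/\log^2D$. Each step costs a power of $D$, and there are $C\log^3D$ steps.

The main ingredient is a distortion bound in terms of \emph{relative} pinching. If the frequency at $n$ singular points is about $N$ and changes by at most $\tau$ over a suitable range of scales, then the points are within $\sqrt{\tau\log D/N}$ of an $(n-2)$-plane, relative to their diameter.
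For bounded $N$, estimates of this kind are in \cite{DLMSV,Alper}. We need one when $\tau$ is almost as large as $N$, where weights centered at different points are no longer comparable. The result may be viewed as a square-summable, codimension two analogue of the simplex lemma of \cite{Logunov}.
We use the Gaussian frequency of Poon \cite{Poon}, because the logarithm of the Gaussian height is semiconvex in the center. A pinched point almost minimizes this function. Hence the function is almost constant on the simplex, and we can find a much smaller simplex on which the weights are comparable.

The second ingredient excludes singular points away from a dense set of points whose pinching is polynomially small. It replaces a compactness argument in \cite{Alper}.
The two ingredients are combined with the discrete Reifenberg theorem of \cite{NV2}, in a tree of good and bad balls modeled on that paper.

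\subsection{Future directions}
Our bound falls short of a polynomial one, and so of Lin's conjecture.
To make it polynomial by this method, one would have to remove two logarithms lost in the distortion bound and its summation over scales, as well as the power of $D$ lost at each step of the covering.

\subsection{Plan of the article}
Section \ref{Prelim} introduces the Gaussian frequency, and Section \ref{Freq} contains the two main estimates for it.
Section \ref{Distortion} proves the distortion bound and a packing lemma.
Section \ref{Spines} treats approximate spines.
Theorem \ref{Main} is proved in Section \ref{Size}, and the other two theorems in Section \ref{Applications}.

\section{Gaussian frequency function and related formulas}\label{Prelim}

Constants $C,c$ depend only on $n$ and $\Lambda$, and we may assume that $D$ is large. We use three parameters,
\[
\delta=D^{-a},\qquad T=D^{a'},\qquad r_*=T^{-a''}.
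\]
The exponents depend only on $n$ and $\Lambda$. They are chosen large in the order $a,a',a''$.

\subsection{Moments}
We multiply $u$ by a cutoff function which equals $1$ on $B_3$ and is supported in $B_4$, and keep the name $u$.
For a constant symmetric matrix $\Lambda^{-1}\le Q\le\Lambda$, let $G_Q(\cdot,t)$ be the centered Gaussian density with covariance $tQ$. Set
\[
H_Q(y,t)=\int|u|^2G_Q(x-y,t)\,dx,\quad
N_Q(y,t)=\frac t{H_Q}\int Q^{ij}\partial_iu\cdot\partial_ju\;G_Q(x-y,t)\,dx.
\]

\begin{lemma}\label{Moments}
For $y\in B_2$, $t\le D^{-3}$ and $m\ge0$,
\[
\int\Big(1+\frac{|x-y|^2}t\Big)^m(|u|^2+t|\nabla u|^2)\,G_Q(x-y,t)\,dx\le C_m(D\log D)^{m+1}H_Q(y,t).
\]
In particular, $N_Q\le D^2/2$.
\end{lemma}

\begin{proof}
By \eqref{Doubling}, $\int_{B_{k\sqrt t}(y)}|u|^2\le C(2k)^{2D}t^{n/2}H_Q$ for $k\ge1$.
The Gaussian decay therefore makes the region $|x-y|^2\ge C_mtD\log D$ negligible, which gives the estimate for $|u|^2$.

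By \eqref{Doubling} and the Caccioppoli inequality that follows from \eqref{Outer}, the squared $H^1(B_4)$-norm of the original map is at most $t^{-CD}H_Q$.
All terms produced by the cutoff are thus at most $e^{-c/t}t^{-CD}H_Q\le tH_Q$.
For the gradient, test \eqref{Outer} with $(1+|x-y|^2/t)^mG_Q$ times the square of the cutoff, and use Young's inequality.
\end{proof}

\subsection{Variational formulas}
Until the end of Section \ref{Size} we fix $x_*\in B_1$ and use linear coordinates in which $A(x_*)=I$. We write $\cS=\cS(u)\cap B_{r_*}(x_*)$.

For $y_0\in\cS$ and $r\le r_*$, the \emph{normalized coordinates at $(y_0,r)$} are $r^{-1}A(y_0)^{-1/2}(x-y_0)$. Apart from the dilation, they distort lengths by a factor $1+O(1/T)$.
In these coordinates we drop the index $Q=I$, and put $h=\log H$ and
\[
W(y,t)=\frac1{H(y,t)}\int|(x-y)\cdot\nabla u-N(y,t)u|^2\,G(x-y,t)\,dx.
\]
The symbol $\theta$ stands for any quantity bounded by $T^Cr$.

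\begin{lemma}\label{Variational}
In normalized coordinates, let $|y|\le T$ and $T^{-2}\le t\le T^2$. Then
\begin{equation}\label{Monotone}
|t\partial_th-N|+|t\partial_tN-W|+|N-N_{A(y)}|\le\theta
\end{equation}
at $(y,t)$. If $X$ is Lipschitz and $|X|+|\nabla X|\le(1+|x-y|)^4G(x-y,t)$, then
\begin{equation}\label{Stress}
\Big|\int2\partial_ju\cdot\partial_ku\,\partial_jX^k-|\nabla u|^2\dv X\Big|\le\theta H(y,t).
\end{equation}
\end{lemma}

\begin{proof}
In these coordinates $|A-I|\le Cr|x|$, and the right-hand sides of \eqref{Outer} and \eqref{Inner} gain a factor $r$.
Lemma \ref{Moments} then gives \eqref{Stress} and the corresponding form of \eqref{Outer}.

Take the center to be the origin. Since $2t\partial_tG=-\dv(xG)$, we have $t\partial_tH=\int u\cdot(x\cdot\nabla u)G$. By \eqref{Outer} with $\phi=G$, this equals $NH+O(\theta H)$.
Using \eqref{Stress} with $X=xG$, we get $t\partial_t(NH)=\int|x\cdot\nabla u|^2G+O(\theta H)$. The first two estimates in \eqref{Monotone} follow.
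For the third, differentiate $N_Q$ along the segment from $Q=I$ to $Q=A(y)$ and use Lemma \ref{Moments}.
\end{proof}

We also need some facts that do not use the equations.
By H\"older's inequality,
\begin{equation}\label{Convex}
y\mapsto h(y,t)+|y|^2/2t\quad\text{is convex.}
\end{equation}
Differentiation under the integral sign gives
\begin{equation}\label{Derivatives}
|\nabla h|\le2\sqrt{N/t},\qquad t^2\nabla^2h\le\frac1H\int|x-y|^2|u|^2G=t(n+2t\partial_th).
\end{equation}
Finally, for $t<t'$,
\begin{equation}\label{Domination}
G(x-y,t)\le(t'/t)^{n/2}\exp\Big(\frac{|y-y'|^2}{2(t'-t)}\Big)G(x-y',t').
\end{equation}

\subsection{Frequency pinching}
For $y\in\cS$ we define, in the coordinates fixed at $x_*$,
\[
\bN(y,t)=N_{A(y)}(y,t)+t^{1/4},\qquad\tau(y,r)=\bN(y,Tr^2)-\bN(y,r^2/T).
\]
By Lemma \ref{Variational} at $(y,\sqrt t)$, the function $N_{A(y)}(y,t)+\frac12t^{1/4}$ is nondecreasing for $t\le r_*^2$. So is $\bN(y,\cdot)$.
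The definition of $\cS$ gives $H_{A(y)}(y,t)=O(t^{5/4})$, so that
\begin{equation}\label{Range}
5/4\le\bN(y,t)\le D^2\qquad\text{for }y\in\cS,\ t\le r_*^2.
\end{equation}
From now on $r\le r_*/T$. Then $\tau(y,r)\ge\frac14\sqrt r\ge T\theta$, so the errors in Lemma \ref{Variational} are always dominated by the pinching.

\section{Main frequency estimates}\label{Freq}

In this section we work in normalized coordinates at $(y_0,r)$.

\subsection{Pinched points almost minimize the height}

\begin{lemma}\label{Valley}
Let $z\in\cS$, $|z|\le2$, and put $\eta=\tau(z,r)+DT^{-1/4}$. For $|y|\le T^{1/4}$ and $1/T\le t\le T/e$,
\[
N(y,t)\le N(z,t)+C\eta,\qquad h(y,t)\ge h(z,t)-C\eta\log T.
\]
\end{lemma}

\begin{proof}
Let $f(s)=h(y,e^s)-h(z,e^s)$. By \eqref{Derivatives}, $|f|\le CDT^{-1/4}$ on $[\log T-1,\log T]$. Hence $f'(s_*)\le CDT^{-1/4}$ at some point $s_*$ of this interval.
For $-\log T\le s\le s_*$, we obtain from \eqref{Monotone}
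\[
N(y,e^s)\le N(y,e^{s_*})+C\eta\le N(z,e^{s_*})+C\eta\le N(z,e^s)+C\eta.
\]
This is the first claim. It gives $f'\le C\eta$ on $[-\log T,s_*]$, and integration from $s_*$ gives the second.
\end{proof}

\subsection{Simplices with comparable weights}

\begin{lemma}\label{Overlap}
There is $\epsilon=\epsilon(n)>0$ with the following property.
Let $z_0,\dots,z_{n-1}\in B_2$ span a simplex of inradius $d>0$ in a hyperplane $V$. Let $1/T\le t\le T$ and $N=N(z_0,t)$.
Suppose that $N\ge6/5$, that $N(z_0,\cdot)\le2N$ on $[t,2t]$, and that
\begin{gather*}
|z_i-z_0|\le\epsilon\sqrt t,\qquad|\nabla_Vh(z_0,t)|\le\epsilon\sqrt{N/t},\\
h(z_i,t)+h(z_0,t)-2h\big(\tfrac{z_0+z_i}2,t\big)\le\epsilon^2
\end{gather*}
for all $i$. Then $Nd^2\le\epsilon^{-2}\,t\max_iW(z_i,t)$.
\end{lemma}

\begin{proof}
Normalize so that $t=1$, $z_0=0$, $H(0,1)=1$ and $V=\{x_n=0\}$. Suppose that $W(z_i,1)<\epsilon^2Nd^2$ for all $i$. We write $\nabla'=\nabla_V$, and $o(1)$ for quantities that tend to zero with $\epsilon$ and $\theta$, uniformly in $N$.

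\emph{Step 1: a common weight.}
Put $\omega_i=G(\cdot-z_i,1)/H(z_i,1)$ and $\omega=\min_i\omega_i$, and let $\|\cdot\|$ be the norm of $L^2(\omega\,dx)$.
The probability densities $|u|^2\omega_i$ satisfy
\[
\int|u|^2\sqrt{\omega_0\omega_i}=\exp\big(h(z_i/2)-\tfrac12h(z_i)-\tfrac12h(0)-|z_i|^2/8\big)\ge e^{-\epsilon^2}.
\]
They are therefore $C\epsilon$-close in $L^1$, and
\begin{equation}\label{TV}
0\le\int|u|^2(\omega_0-\omega)\le C\epsilon.
\end{equation}
Note that $\partial_n\omega=-x_n\omega$ and $|\nabla'\omega+x'\omega|\le\epsilon\omega$.

\emph{Step 2: the derivatives along $V$ are small.}
The functions $v_i=(x-z_i)\cdot\nabla u-N(z_i,1)u$ satisfy $\|v_i\|\le\epsilon d\sqrt N$. Moreover $v_0-v_i$ equals $z_i\cdot\nabla u$ minus a constant multiple of $u$.
Every unit vector $f\in V$ is a combination of the $z_i$ with coefficients at most $C/d$. So there is $\lambda_f\in\R$ with
$\|\partial_fu-\lambda_fu\|\le C\epsilon\sqrt N$.
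Taking the product with $u$ and integrating by parts, we find
\[
2\lambda_f\|u\|^2=\int|u|^2(x\cdot f)\,\omega+O(\epsilon\sqrt N)=\partial_fh(0,1)+O(\sqrt{\epsilon N}).
\]
The last step uses \eqref{TV} and the bound $\int|x|^2|u|^2\omega_0\le CN$ from \eqref{Derivatives}.
Thus $\|\nabla'u\|^2\le C\epsilon N$.

The hypothesis on $[1,2]$ gives $\int|\nabla u|^2e^{|x|^2/4}\omega_0\le e^{CN}$. Splitting the integral at $|x|^2=N/\sqrt\epsilon$, we conclude that
\begin{equation}\label{Tangential}
\|(1+|x|)\nabla'u\|=o(1)N.
\end{equation}
Since $x_n\partial_nu=Nu+v_0-x'\cdot\nabla'u$, it follows that
\begin{equation}\label{Normal}
\|x_n\partial_nu\|=(1+o(1))N.
\end{equation}

\emph{Step 3.} We use \eqref{Stress} with $X=x_n\omega e_n$:
\[
\int(|\partial_nu|^2-|\nabla'u|^2)(1-x_n^2)\,\omega+2\int x_n\partial_nu\cdot(\nabla'\omega\cdot\nabla'u)=O(\theta).
\]
We have $\|\partial_nu\|^2\le N$, because $\omega\le\omega_0$. Together with \eqref{Tangential} and \eqref{Normal}, this gives $N^2\le N+o(1)N^2$, which contradicts $N\ge6/5$.
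\end{proof}

\section{Distortion bound}\label{Distortion}

We write $\Vol(y_0,\dots,y_{n-1})$ for the $(n-1)$-dimensional volume of the simplex with these vertices.

\subsection{Relative pinching controls flatness}

\begin{proposition}\label{Flat}
Let $y_0,\dots,y_{n-1}\in\cS$ have diameter at most $r\le r_*/T$, and let $\tau=\max_i\tau(y_i,r)$. Then
\[
\Vol(y_0,\dots,y_{n-1})\le Cr^{n-1}\Big(\frac{\tau\log D}{\bN(y_0,r^2)}\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
We use normalized coordinates at $(y_0,r)$. Let $\Delta$ be the simplex, $V$ its hyperplane and $d$ its inradius, and put $N_0=\bN(y_0,r^2)$.
It suffices to show that $N_0d^2\le C\tau\log D$.
Set $\tau'=(\tau+DT^{-1/4})\log T$. Lemma \ref{Valley}, applied at each vertex, gives for $1/T\le t\le T/e$ and $|y|\le T^{1/4}$
\begin{equation}\label{Heights}
|h(y_i,t)-h(0,t)|\le C\tau',\qquad h(y,t)\ge h(0,t)-C\tau',
\end{equation}
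as well as $N(y,t)\le N_0+C\tau'$. Let $c_1$ be small compared with $\epsilon^2$.

\emph{Case 1: $\tau'\le c_1$.}
By \eqref{Monotone} there is $t\in[4\epsilon^{-2},8\epsilon^{-2}]$ with $W(y_i,t)\le C\tau$ for all $i$.
We check the hypotheses of Lemma \ref{Overlap} for $z_i=y_i$.
The second differences are at most $C\tau'$ by \eqref{Heights}.
By \eqref{Derivatives}, $\nabla^2h\le CN_0/t$ on $B_{\sqrt t}$. Since $0$ minimizes $h(\cdot,t)$ there up to $C\tau'$, this forces $|\nabla h(0,t)|^2\le C\tau'N_0/t$.
The conditions on the frequency follow from \eqref{Range} and $\tau\le c_1$.
Lemma \ref{Overlap} gives $N_0d^2\le C\tau$.

\emph{Case 2: $\tau'>c_1$.}
Put $\sigma=\max\{\tau',1\}$, so that $\sigma\le C\tau\log D$. We must show that $N_0d^2\le C\sigma$.
We may assume that $\sigma/N_0$ and $\sigma/(N_0d^2)$ are as small as we wish.
Let $t_0=1/\sigma$. By \eqref{Convex} and \eqref{Heights},
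\begin{equation}\label{Osc}
|h(y,t)-h(0,t)|\le C\sigma\qquad\text{for }y\in\Delta,\ t\in[t_0/10,10t_0].
\end{equation}
By \eqref{Monotone}, $N(y,t)\ge h(y,t)-h(y,t/e)-\theta$. Hence $|N(y,t)-N_0|\le C\sigma$ for $y\in\Delta$ and $t\in[t_0,4t_0]$, and
\begin{equation}\label{AverageW}
\int_{t_0}^{2t_0}W(y,t)\,\frac{dt}t\le C\sigma\qquad\text{for }y\in\Delta.
\end{equation}

Let $\Delta'$ be the copy of $\Delta$ shrunk by one half about its barycenter. Put $\alpha=c_2\sigma^{-1/2}$, with $c_2$ small compared with $\epsilon$.
For $z\in\Delta'$ consider the small simplex with vertices $z_i=z+\alpha y_i\in\Delta$.

For $t\in[t_0,2t_0]$, the function $g=h(\cdot,t)+|\cdot|^2/2t$ is convex, with oscillation at most $C\sigma$ on $\Delta$.
Its second differences $g(z_i)+g(z_0)-2g(\frac{z_0+z_i}2)$ are nonnegative and dominate those of $h$.
Average them over $z$ against a probability density supported in $\Delta'$ which is a fixed smooth function of the barycentric coordinates. After moving the differences onto the density, we see that the averages are at most $C\alpha^2\sigma=Cc_2^2$.
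By \eqref{AverageW} and Markov's inequality, there are $z\in\Delta'$ and $t\in[t_0,2t_0]$ for which all these second differences are at most $\epsilon^2$ and all $W(z_i,t)\le C\sigma$.

We also have $|z_i-z_0|\le2\alpha\le\epsilon\sqrt t$.
Finally, $\Delta$ contains a ball of $V$ with center $z$ and radius $d/2$. By convexity,
\[
|\nabla_Vh(z,t)|\le C\sigma/d\le\epsilon\sqrt{N(z,t)/t},
\]
where the second inequality holds because $\sigma/(N_0d^2)$ is small.
Lemma \ref{Overlap} now gives $N_0\alpha^2d^2\le Ct\sigma\le C$, that is, $N_0d^2\le C\sigma$.
\end{proof}

\subsection{Packing}
For a measure $\mu$, put $\beta_\mu^2(z,s)=\inf_Ls^{-n}\int_{B_s(z)}\dist(y,L)^2\,d\mu$, where $L$ ranges over affine $(n-2)$-planes. We use the discrete Reifenberg theorem.

\begin{theorem}[Naber--Valtorta \cite{NV2}]\label{Reifenberg}
There are $\delta_R(n),C_R(n)>0$ with the following property.
Let $B_{s_i}(x_i)\subset B_2$ be disjoint balls with $x_i\in B_1$, and let $\mu=\sum s_i^{n-2}\delta_{x_i}$. If
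\[
\int_{B_t(y)}\int_0^t\beta_\mu^2(z,s)\,\frac{ds}s\,d\mu(z)<\delta_R^2\,t^{n-2}
\]
for every $B_t(y)\subset B_2$, then $\mu(B_1)\le C_R$.
\end{theorem}

We need a version in terms of volumes of simplices. Such volumes are known to be comparable with $\beta$-numbers for Ahlfors regular measures; see \cite{LW}. We obtain the necessary regularity from a minimal counterexample.

\begin{lemma}\label{Packing}
There are $M_0(n),\epsilon_0(n)>0$ with the following property.
Consider finitely many points $x_i$ in a ball of radius $R$, radii $0<s_i\le R$, and measurable functions $b_i\ge0$ on $[s_i,4R]$. Suppose that:
\begin{enumerate}
\item[(i)] $|x_i-x_j|\ge\max\{s_i,s_j\}$ for $i\ne j$;
\item[(ii)] $\sup b_i^2+\int_{s_i}^{4R}b_i(s)^2\,ds/s\le\epsilon_0$;
\item[(iii)] any $n$ of the points with diameter at most $s\le4R$ span a simplex of volume at most $s^{n-1}\max b_i(s)$, the maximum being taken over these points.
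\end{enumerate}
Then $\sum s_i^{n-2}\le M_0R^{n-2}$.
\end{lemma}

\begin{proof}
Let $M_0=2^{n}C_R$. Take a counterexample with the least number of points, scale it to lie in $B_1$ with $R=1$, and put $\mu=\sum s_i^{n-2}\delta_{x_i}$.

By minimality, the points in a ball of radius $s$ that have $s_i\le s$ carry mass at most $(M_0+1)s^{n-2}$.
In view of (i), $\mu(B_s(x))\le Cs^{n-2}$ whenever this ball contains two of the points, and also whenever $x=x_i$ and $s\ge s_i$.

If $s\le1$ and $B_s(x_i)$ contains another point, then $\mu(B_s(x_i))>s^{n-2}$. Otherwise we could delete the other points of this ball and increase $s_i$ to $s$. This preserves (i)--(iii) and gives a smaller counterexample.

We now verify the hypothesis of Theorem \ref{Reifenberg} on a ball $B_t(y)$.
Only pairs $(z,s)$ for which $B_s(z)$ contains a second point contribute. If there is such a pair, then $\mu(B_{2t}(y))\le Ct^{n-2}$.
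For such a pair, let $s^2\lambda_1\ge\dots\ge s^2\lambda_n$ be the eigenvalues of the covariance matrix of the normalized restriction of $\mu$ to $B_s(z)$. Then $\beta_\mu^2(z,s)\le C\lambda_{n-1}$.
By the Cauchy--Binet formula, the $(n-1)$-th elementary symmetric function of the eigenvalues is a constant multiple of the mean squared volume of a random simplex. So (iii) gives
\begin{equation}\label{Product}
\lambda_1\cdots\lambda_{n-1}\le\frac C{\mu(B_s(z))}\sum_{x_j\in B_s(z)}s_j^{n-2}b_j(2s)^2.
\end{equation}

Fix a small $\eta=\eta(n)$. Suppose first that $s\le1$ and that $s_j\le\eta s$ for all $x_j\in B_s(z)$.
The $\eta s$-neighborhood of any $(n-3)$-plane then carries mass at most $C\eta s^{n-2}\le\frac12\mu(B_s(z))$ in $B_s(z)$. Hence $\lambda_{n-2}\ge c$.
By \eqref{Product}, Fubini's theorem and (ii), these pairs contribute at most $C\epsilon_0t^{n-2}$.

For the other pairs, \eqref{Product} gives $\beta_\mu^2\le C\epsilon_0^{1/(n-1)}$. Those with $s\le1$ have $d\mu\,ds/s$-measure at most
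\[
\sum_{x_j\in B_{2t}(y)}\int_{s_j}^{s_j/\eta}\mu(B_s(x_j))\,\frac{ds}s\le Ct^{n-2},
\]
and the same bound is clear for those with $1<s\le t$.
For small $\epsilon_0$, Theorem \ref{Reifenberg} applies to the disjoint balls $B_{s_i/2}(x_i)$. It gives $\mu(B_1)\le2^{n-2}C_R$, a contradiction.
\end{proof}

\section{Approximate spines}\label{Spines}

\begin{lemma}\label{Clearing}
There is $\epsilon_1=\epsilon_1(n)>0$ such that the following cannot occur for $r\le r_*/T$.
A point $y\in\cS$ has a nearest point $m_0$ in a finite set $\cM\subset\cS$, and:
\begin{enumerate}
\item[(i)] $D^3r\le|y-m_0|\le D^5r$;
\item[(ii)] $\tau(m,r)\le\delta$ for all $m\in\cM\cap B_{r/2}(m_0)$;
\item[(iii)] there is an $(n-2)$-plane $L'$ with $\dist(m_0,L')\le\epsilon_1r$, such that every point of $L'\cap B_{r/3}(m_0)$ is within $\epsilon_1r$ of $\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the exponents in $D^C$ do not depend on $a,a',a''$.

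\emph{Step 1: position of $y$.}
By (iii), there are $m_1,\dots,m_{n-2}\in\cM$ within $2\epsilon_1r$ of the points $m_0+\frac r4e_i$, where the $e_i$ form an orthonormal basis of the directions of $L'$.
Let $L$ be the affine span of $m_0,\dots,m_{n-2}$, and let $\zeta_y$ be the component of $y-m_0$ along $L$.
Again by (iii), some $m\in\cM\cap B_{r/2}(m_0)$ satisfies $(m-m_0)\cdot\zeta_y\ge r|\zeta_y|/8$.
Proposition \ref{Flat} gives $\dist(m,L)\le Cr\sqrt{\delta\log D}$.
Since $m_0$ is a nearest point, $2(y-m_0)\cdot(m-m_0)\le r^2$. Together these inequalities give $|\zeta_y|\le5r$.

Pass to normalized coordinates at $(m_0,r)$, and put $N=N(0,1)$. Then dilate so that $|y|^2=2N$, and normalize $H(0,1)=1$. We write $G=G(\cdot,1)$.
Now $D^{-C}\le|m_i|\le CD^{-2}$ for $i\ge1$, and $|\zeta_y|\le CD^{-2}$.
We use cylindrical coordinates $(\varrho,\varphi,\zeta)$ about $L$, with $\zeta\in L$.

\emph{Step 2: $u$ is almost homogeneous and almost invariant along $L$.}
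By (ii) and Lemma \ref{Valley}, $|N(m_i,t)-N|\le C\delta$ for $t\in[1,2]$.
Choose $t\in[1+D^{-2},1+2D^{-2}]$ with $W(m_i,t)\le CD^2\delta$ for all $i$.
By \eqref{Domination}, $G\le CG(\cdot-m_i,t)$. By \eqref{Monotone} and \eqref{Derivatives}, $H(m_i,t)\le C$. Hence
\[
\int|(x-m_i)\cdot\nabla u-Nu|^2G\le CD^2\delta\qquad\text{for }0\le i\le n-2.
\]
Taking differences gives $\int|\nabla_Lu|^2G\le D^C\delta$. With the Cauchy--Schwarz inequality and Lemma \ref{Moments} for the term $\zeta\cdot\nabla_Lu$, we obtain
\begin{equation}\label{Symmetric}
\int\big(|\nabla_Lu|^2+|\varrho\,\partial_\varrho u-Nu|^2\big)G\le D^C\delta^{1/2}.
\end{equation}

\emph{Step 3: a thin ring through $y$ carries energy.}
Let $\ell=D^{-a_0}$, with $a_0\ge1$ to be chosen. Let $0\le\chi(\varrho,\zeta)\le1$ be a cutoff function with $|\nabla\chi|\le C/\ell$, equal to $1$ within distance $\ell$ of $(\varrho_y,\zeta_y)$ and to $0$ beyond distance $2\ell$.
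On its support $G$ is comparable to $G(y)$.

The measure $\varrho^{2N}G\,dx$ is a product measure in the variables $(\log\varrho,\varphi,\zeta)$.
Its first factor is log-concave with variance at most $C$. It therefore satisfies a Poincar\'e inequality with constant $C$ \cite{Bobkov}, and so does its product with the Gaussian factor in $\zeta$.
Apply this inequality to $\varrho^{-N}|u|$ for each fixed $\varphi$. By \eqref{Symmetric}, there is a function $g(\varphi)$ with
\[
\int\big||u|-\varrho^Ng(\varphi)\big|^2G\le D^C\delta^{1/2}.
\]
The radial factor $\varrho^{2N+1}e^{-\varrho^2/2}d\varrho$, once normalized, has density at least $c$ near $\varrho_y\approx\sqrt{2N}$. So the set $\{\chi=1\}$ carries a fraction at least $c\ell^{n-1}$ of $\int\varrho^{2N}g^2G$.
If $a$ is large compared with $a_0$, it follows that $G(y)\int\chi|u|^2\ge c\ell^{n-1}$. By \eqref{Symmetric},
\begin{equation}\label{Ring}
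G(y)\int\chi|\nabla u|^2\ge c\ell^{n-1}.
\end{equation}

\emph{Step 4: this energy is equidistributed in $\varphi$.}
Let $\psi\ge0$ be a function of $\varphi$ with mean value $1$, supported within $\ell/\varrho_y$ of $\varphi_y$, and with $\psi\le CD/\ell$. Let $\Psi$ be a periodic primitive of $\psi-1$ vanishing at some point.
We use \eqref{Stress} with $X=\Psi\chi\,\partial_\varphi$, multiplied by a suitable constant. Since $\partial_\varphi$ is a Killing field, the integrand is
\[
\Psi'\chi\big(|\nabla u|^2-2|\partial_\varrho u|^2-2|\nabla_Lu|^2\big)
+2\Psi\,\partial_\varphi u\cdot(\partial_\varrho\chi\,\partial_\varrho u+\nabla_L\chi\cdot\nabla_Lu).
\]
By \eqref{Symmetric} we may drop $\nabla_Lu$ and exchange $\partial_\varrho u$ with $Nu/\varrho$, at the cost of an error $D^C\ell^{-C}\delta^{1/4}/G(y)$ in the integral.
Integrating by parts in $\varphi$ and in $\varrho$, we have
\[
\int2\Psi\,\partial_\varrho\chi\,\frac N\varrho\,u\cdot\partial_\varphi u\,dx=\int2\Psi'\chi\,\frac N\varrho\,u\cdot\partial_\varrho u\,dx.
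\]
Up to the same error, this cancels the term $-2\Psi'\chi|\partial_\varrho u|^2$.
Thus $G(y)\big|\int(\psi-1)\chi|\nabla u|^2\big|\le D^C\ell^{-C}\delta^{1/4}$. For $a$ large, \eqref{Ring} yields
\begin{equation}\label{Box}
c\ell^{n-1}\le G(y)\int\psi\chi|\nabla u|^2\le CD\ell^{-1}G(y)\int_{B_{C\ell}(y)}|\nabla u|^2.
\end{equation}

\emph{Step 5.} By \eqref{Range} and \eqref{Monotone}, $t\partial_th(y,t)\ge6/5$ for $\ell^2\le t\le1$. By \eqref{Domination}, $G(y)H(y,D^{-2})\le CD^n$. Therefore
\[
G(y)\int_{B_{C\ell}(y)}|\nabla u|^2\le CD^2\ell^{n-2}G(y)H(y,\ell^2)\le D^C\ell^{n-2+12/5}.
\]
Now \eqref{Box} gives $1\le D^C\ell^{2/5}$. This is false for a large $a_0$, which we fix before choosing $a$.
\end{proof}

\section{Size estimate}\label{Size}

\subsection{Minkowski-type estimate}
Put $R_0=r_*/T^2$ and fix $0<r\le R_0$. For $R\in[r,R_0]$, we call $E\subset\cS\cap B_{R_0}(x_*)$ an \emph{$(R,\bar N)$-set} if it lies in a ball of radius $R$ and $\bN(y,T^2R^2)\le\bar N$ for all $y\in E$.

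\begin{lemma}\label{Covering}
Let $\kappa=c/\log^2D$, with $c$ small, and let $\bar N\le D^2$. Every $(R,\bar N)$-set is the union of:
\begin{enumerate}
\item[(a)] $(R_i,\bar N)$-sets with $\sum R_i^{n-2}\le\frac12R^{n-2}$;
\item[(b)] $(R_i',(1-\kappa)\bar N)$-sets with $\sum(R_i')^{n-2}\le D^CR^{n-2}$;
\item[(c)] a set covered by $D^C(R/r)^{n-2}$ balls of radius $r$.
\end{enumerate}
\end{lemma}

We first deduce the main theorem from this lemma.

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\mathfrak m(\bar N)$ be the least constant such that every $(R,\bar N)$-set can be covered by at most $\mathfrak m(\bar N)(R/r)^{n-2}$ balls of radius $r$. It is finite, since $r$ is fixed.
Lemma \ref{Covering} gives
\[
\mathfrak m(\bar N)\le\tfrac12\mathfrak m(\bar N)+D^C\big(1+\mathfrak m((1-\kappa)\bar N)\big).
\]
By \eqref{Range}, $\mathfrak m(\bar N)=0$ for $\bar N<5/4$. Starting from $\bar N=D^2$, we reach this range in $C\log^3D$ steps. Hence $\mathfrak m(D^2)\le\exp(C\log^4D)$.

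By \eqref{Range} again, $\cS\cap B_{R_0}(x_*)$ is an $(R_0,D^2)$-set. Covering $B_1$ by $D^C$ such regions, we obtain \eqref{MainEstimate} for $r\le cR_0$. For larger $r$ the estimate is trivial, because $R_0$ is a fixed power of $1/D$.
\end{proof}

\subsection{Efficient covering}

\begin{proof}[Proof of Lemma \ref{Covering}]
Let $E\subset B_R(x_0)$ be an $(R,\bar N)$-set. Fix a small $\rho=\rho(n)\le\epsilon_1/11$. The constant in $\kappa$ will be chosen after $\rho$.
Put $r_j=\rho^jR$, and let $J$ be the largest index with $r_J\ge T^3r$. If there is none, then $E$ itself satisfies (c).
Define the decreasing sets
\[
\cP_j=\{y\in E:\bN(y,r_j^2/T)\ge(1-\kappa)\bar N\}.
\]
By monotonicity, every $y\in\cP_j$ satisfies
\begin{equation}\label{Carleson}
\sup_{r_j\le s\le\sqrt TR}\tau(y,s)\le\kappa\bar N,\qquad\int_{r_j}^{\sqrt TR}\tau(y,s)\,\frac{ds}s\le C\kappa\bar N\log D.
\end{equation}

\emph{Step 1: the tree.}
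We construct finite sets $\cC_0=\{x_0\},\cC_1,\dots,\cC_J$. A point of $\cC_j$ is called a node of generation $j$ and radius $r_j$.

Such a node $x$ is \emph{good} if $\cP_j\cap B_{4r_j}(x)$ contains $n-1$ points, each at distance at least $\rho r_j$ from the affine span of the preceding ones. We fix such points, call them the anchors of $x$, and denote their span by $L_x$.
By Proposition \ref{Flat} and \eqref{Carleson},
\begin{equation}\label{NearPlane}
\dist(y,L_x)\le\rho r_j/2\qquad\text{for }y\in\cP_j\cap B_{4r_j}(x).
\end{equation}
Otherwise $x$ is \emph{bad}. In that case $\cP_j\cap B_{4r_j}(x)$ lies within $\rho r_j$ of an $(n-3)$-plane.

Let $\cC_{j+1}$ be a maximal $r_{j+1}$-separated subset of
\[
\bigcup_{x\in\cC_j\text{ good}}\big(L_x\cap B_{5r_j}(x)\big)\ \setminus\ \bigcup_{i\le j}\ \bigcup_{x\in\cC_i\text{ bad}}B_{r_i}(x).
\]
All nodes lie in $B_{6R}(x_0)$. From \eqref{NearPlane} we get by induction
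\begin{equation}\label{Cover}
\cP_j\subset\bigcup_{x\in\cC_j}B_{2r_j}(x)\ \cup\ \bigcup_{i<j}\ \bigcup_{x\in\cC_i\text{ bad}}B_{2r_i}(x).
\end{equation}

\emph{Step 2: packing of nodes.}
Define the \emph{content} of a family of nodes as the sum of the $(n-2)$-th powers of their radii.
We claim that a family of nodes of positive generations that satisfies Lemma \ref{Packing}(i) has content at most $M_0(6R)^{n-2}$.

A node $x$ of generation $j\ge1$ is an affine combination of the anchors of a node of generation $j-1$, with coefficients at most $C(\rho)$. These anchors belong to $\cP_{j-1}$ and lie within $9r_j/\rho$ of $x$. For $s\ge r_j$ put
\[
b_x(s)^2=C(\rho)\,\frac{\log D}{\bar N}\sum_{y}\tau(y,20s/\rho),
\]
where $y$ ranges over these anchors.
The multivector of a simplex is affine in each vertex, so Proposition \ref{Flat}, applied to anchors, gives condition (iii) of Lemma \ref{Packing}.
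By \eqref{Carleson}, the quantity in condition (ii) is at most $C(\rho)\kappa\log^2D\le\epsilon_0$. This proves the claim.

The claim applies to the family of all bad nodes, unless $x_0$ is bad, in which case it is the only node. It also applies to $\cC_J$ if $J\ge1$.
For a bad node $x\in\cC_i$, the set $\cP_i\cap B_{4r_i}(x)$ is covered by $C(n)\rho^{3-n}$ balls of radius $\rho r_i$.
The resulting pieces have total content at most $C(n)\rho R^{n-2}\le\frac12R^{n-2}$. These are the sets in (a).

\emph{Step 3: quiet nodes.}
A good node $x\in\cC_j$, $j\ge1$, is \emph{quiet} if some point $m(x)\in\cP_j\cap B_{10r_j}(x)$ satisfies
\[
\bN(m(x),T^2r_j^2)-\bN(m(x),r_j^2/T^2)\le\delta.
\]
If it is not quiet, there is an integer multiple $q$ of $\delta/2$ with $0<q\le D^2$ and
\[
\sup_{\cP_j\cap B_{10r_j}(x)}\bN(\cdot,r_j^2/T^2)<q<\sup_{\cP_j\cap B_{10r_j}(x)}\bN(\cdot,T^2r_j^2).
\]
Suppose that $x\in\cC_j$ and $x'\in\cC_{j'}$ have the same $q$ and that $r_{j'}\le r_j/T^2$.
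Then $|x-x'|\ge r_j$. Otherwise $\cP_{j'}\cap B_{10r_{j'}}(x')\subset\cP_j\cap B_{10r_j}(x)$, and the two displayed inequalities would contradict monotonicity.

Sort the good nodes that are not quiet by the value of $q$, and by the residue of their generation modulo an integer of size $C\log D$.
This gives $D^C$ families, and Step 2 applies to each.
Call a node \emph{marked} if it is not quiet or if its generation is $0$ or $J$. We have shown that the marked nodes have content at most $D^CR^{n-2}$.

\emph{Step 4: the remaining points.}
Let $y\in E$ lie in none of the sets in (a). We claim that there is a marked node $x\in\cC_i$ with $|y-x|\le D^6r_i$, such that
\begin{equation}\label{Drop}
i=J\qquad\text{or}\qquad y\notin\cP_{i'}\text{ for some }i'\text{ with }r_{i'}\ge r_i/T.
\end{equation}
If $y\in B_{4r_i}(x)$ for a bad node $x\in\cC_i$, then $y\notin\cP_i$ and the claim holds. Assume that there is no such node.

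Let $j$ be the largest index with $\dist(y,\cC_j)\le D^4r_j$. If $j=J$, we are done.
Otherwise $y\notin\cP_{j+1}$ by \eqref{Cover}. Put $B=B_{10D^4r_j}(y)$.
If $B$ contains a marked node of generation $j+1$, the claim holds.
If $B$ meets $B_{2r_i}(x)$ for a bad node $x\in\cC_i$ with $i\le j$, then $|y-x|\ge4r_i$ forces $r_i\le5D^4r_j$, and again the claim holds.

Suppose that neither occurs, and let $\cM=\{m(x):x\in\cC_{j+1}\cap B\}$.
The node of $\cC_j$ nearest to $y$ is good, so there is a node of $\cC_{j+1}$ within $6r_j$ of it. Together with the choice of $j$, this gives
\[
D^3r_j\le\dist(y,\cM)\le2D^4r_j.
\]
Let $m_0\in\cM$ be nearest to $y$. By \eqref{Cover}, $m_0\in B_{2r_j}(x)$ for a good node $x\in\cC_j$, and $\dist(m_0,L_x)\le\rho r_j$ by \eqref{NearPlane}.
Every point of $L_x\cap B_{r_j/3}(m_0)$ is within $r_{j+1}$ of $\cC_{j+1}\cap B$, and hence within $11\rho r_j$ of $\cM$.
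Finally, $\tau(m,r_j)\le\delta$ for all $m\in\cM$. This contradicts Lemma \ref{Clearing}, and the claim is proved.

For each marked node $x\in\cC_i$, cover $B_{D^6r_i}(x)$ by $D^C$ balls of radius $r_i/T^3\ge r$.
The points satisfying the second alternative in \eqref{Drop} have $\bN(y,r_i^2/T^4)<(1-\kappa)\bar N$, so they form the sets in (b).
For $i=J$ we use $D^C$ balls of radius $r$ instead, which gives (c).
In both cases the required bound follows from Step 3.
\end{proof}

\section{Partitions, elliptic equations and eigenfunctions}\label{Applications}

\begin{proof}[Proof of Theorem \ref{MainPartition}]
Write $\lambda_k=\lambda_1(\Omega_k)$. The target and domain variations of \cite[Section 2.2]{Alper} read
\begin{gather*}
\int|\nabla u|^2\phi+u\cdot(\nabla\phi\cdot\nabla u)=\sum_k\lambda_k\int u_k^2\phi,\\
\int2\partial_ju\cdot\partial_lu\,\partial_jX^l-|\nabla u|^2\dv X=2\sum_k\lambda_k\int u_k\,X\cdot\nabla u_k.
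\end{gather*}
Hence $u(x_0+R\,\cdot)$ is $\Lambda$-stationary with $A=I$ and $\Lambda=1$.
The almost monotonicity of the generalized frequency, in the same section of \cite{Alper}, gives
\[
s\,\frac d{ds}\log\int_{\partial B_s(x)}|u|^2\le C(n)(1+\mathcal I)\qquad\text{for }x\in B_{2R}(x_0),\ s\le8R.
\]
So the doubling index is at most $C(n)(1+\mathcal I)$.
Singular points of the interface have vanishing order at least $3/2$ by \cite{ST}, and thus belong to $\cS(u)$.
Theorem \ref{Main} applies. For maps into a tree, take $\lambda_k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainLinear}]
(A) The solution belongs to $W^{2,2}_{\rm loc}$ and to $C^{1,\alpha}_{\rm loc}$ for every $\alpha<1$.
Multiplying the equation by $\phi v$ and by $2X\cdot\nabla v$ gives \eqref{Outer} and \eqref{Inner} for $u=v$, with a larger $\Lambda$.
The set $\{v=|\nabla v|=0\}$ is contained in $\cS(v)$, so Theorem \ref{Main} applies.

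(B) The map $u=\nabla v$ is locally Lipschitz and satisfies $|\dv(A\nabla u)|\le C(|u|+|\nabla u|)$. It is therefore stationary, as in (A). Its zeros have order at least $1$, rather than $5/4$.
On the other hand, the symmetry of $\nabla^2v$ and the equation give
\begin{equation}\label{Elliptic}
|\nabla u|\le C(|\nabla_Vu|+|u|)\qquad\text{for every hyperplane }V.
\end{equation}
We repeat the proof of Theorem \ref{Main} with $\cS(u)$ replaced by $\{u=0\}$, and with $5/4$ and $6/5$ replaced by $1$ and $9/10$. Only two steps need a change.

In Lemma \ref{Overlap}, the estimates \eqref{Tangential} and \eqref{Normal} already contradict \eqref{Elliptic}, since the term $|u|$ carries a factor $\theta$ in normalized coordinates.

In Step 5 of Lemma \ref{Clearing}, apply \eqref{Elliptic} at each point with $V$ spanned by $L$ and the radial direction. By \eqref{Symmetric}, the middle term of \eqref{Box} is then at most
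\[
D^C\ell^{n-1}G(y)H(y,\ell^2)+D^C\ell^{-C}\delta^{1/2}\le D^C\ell^{n-1+9/5}.
\]
This again contradicts \eqref{Box}.

(C) The function $v(x,s)=e^{\sqrt\lambda s}\varphi(x)$ is harmonic on the product of the manifold with $\R$.
By the doubling estimate of Donnelly and Fefferman \cite{DF}, its doubling index in each of finitely many coordinate balls is at most $C\sqrt\lambda$.
Its singular set is $\{\varphi=|\nabla\varphi|=0\}\times\R$.
Part (A) in dimension $n+1$ bounds the volume of the $r$-neighborhood of $\{\varphi=|\nabla\varphi|=0\}$ by $\exp(C\log^4\lambda)r^2$, and the claim follows.
\end{proof}

\end{document}
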